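\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\title{Griffiths groups of ordinary abelian threefolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{mthm}{Theorem}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\Int}{\mathrm{int}}
\newcommand{\Cer}{\mathrm{Cer}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\II}{\mathscr{I}}
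\newcommand{\OO}{\mathscr{O}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\fa}{\mathfrak{a}}
\def\Ff{{\mathbb{F}}}
\def\Qq{{\mathbb{Q}}}
\def\Zz{{\mathbb{Z}}}
\def\Aa{{\mathbb{A}}}

\begin{document}

\parindent0em
\parskip.5em

\begin{abstract}
We show that an ordinary abelian threefold over an algebraically closed field of characteristic $p$ has a Griffiths group of infinite rank, unless it is isogenous to one defined over a finite field. The threefold need not be generic and need not degenerate anywhere. The main tools are Chai's density theorem and an auxiliary section on a cover of the moduli space of curves of genus three.
\end{abstract}

\maketitle

\section*{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$. For a smooth projective $k$-variety $Y$ let $\Griff^i(Y)$ be the group of homologically trivial cycles of codimension $i$ modulo algebraic equivalence. If $C$ is a smooth projective curve of genus three, let $\iota\colon C\to J(C)$ be the map $x\mapsto 4x-K_C$ and put
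$$z(C):=\iota_*[C]-(-\iota)_*[C].$$
Up to algebraic equivalence this is the image of the usual Ceresa cycle under multiplication by $4$. It is homologically trivial, because $-1$ acts trivially on cohomology of even degree. So for an abelian threefold $A/k$, every isogeny $\psi\colon J(C)\to A$ gives an element $\psi_*z(C)$ of $\Griff^2(A)$.

We are concerned with the question of which $A$ have a Griffiths group of infinite rank. If $A$ is isogenous to an abelian variety defined over $\ol\Ff_p$, then $\Griff^2(A)\otimes\Qq=0$ by a theorem of Soul\'e \cite{soule}. Our main theorem says that among ordinary threefolds there are no other exceptions.

\begin{mthm}(see Theorem~\ref{thm-infinite})\label{thm-main}
Let $A/k$ be an ordinary abelian threefold which is not isogenous to an abelian variety defined over $\ol\Ff_p$.
\begin{enumerate}
\item[(a)] The cycles $\psi_*z(C)$ span an infinite-dimensional subspace of $\Griff^2(A)\otimes\Qq$.
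\item[(b)] If $A$ is an isogeny factor of an abelian variety $Y$ of dimension $g$, then $\Griff^i(Y)\otimes\Qq$ is infinite-dimensional for $2\le i\le g-1$.
\end{enumerate}
\end{mthm}

Thus the Griffiths group of an ordinary abelian threefold has rank zero or infinity, and its isogeny class decides which. There is no restriction on $p$ or on $\End(A)$. The theorem applies in particular over $\ol{\Ff_p(t)}$, and to threefolds with good reduction everywhere. Some condition on the $p$-rank is necessary. If $E_0$ is a supersingular elliptic curve and $E$ is any elliptic curve, then the motive of $E\times E_0^2$ is built from motives of curves and surfaces, so that its Griffiths group is torsion. We do not treat the other non-ordinary threefolds.

The proof has two steps, both over a global function field. In the first step we show that on $A$ the $\ell$-adic Abel--Jacobi classes of the cycles $\psi_*z(C)$ cannot all vanish in a quotient of dimension at least five of the primitive third cohomology (Theorem~\ref{thm-nonvan}). The point is that the Ceresa class has small monodromy on each component of the divisor of hyperelliptic and reducible curves. In the second step we use endomorphisms of the reductions of $A$ to show that, if the rank were finite, then many components of these classes would vanish (Lemma~\ref{lem-key}).

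In characteristic zero, Ceresa \cite{ceresa} proved that his cycle is non-trivial for the generic curve, and Clemens \cite{clemens} found the first Griffiths groups of infinite rank. Nori \cite{nori} proved the analogue of Theorem~\ref{thm-main}(a) for the generic complex abelian threefold, and the idea of moving Ceresa cycles by isogenies is his. Examples over $\ol\Qq$ are due to Schoen \cite{schoen86}, and recently Shnidman and Sweeting \cite{ss} treated the cubes of certain elliptic curves by means of semistable reduction. As Kahn points out in \cite{kahn}, few of the known constructions carry over to positive characteristic. There Fakhruddin \cite{fakh} proved Ceresa's theorem, and Zelinsky \cite{zelinsky} found particular abelian threefolds over global fields with non-trivial Griffiths group. For the torsion groups which occur over $\ol\Ff_p$ see \cite{schoen99} and \cite{scsu}.

Several of our arguments have models elsewhere. The monodromy of the Ceresa class is well known over $\mathbb{C}$ from work of Johnson and Hain (cf.~\cite{hain}). The auxiliary section is in the spirit of Runge's method and of \cite{cz}, and the averaging in Section~\ref{sec-boundary} follows the pattern of \cite{emm}. The use of Chebotarev's theorem to find specializations of large order goes back to Schoen (cf.~\cite{schoen99}).

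\section*{Notation}
For a field $K$ we put $\Gal(K):=\mathrm{Aut}(\ol K/K)$. Finite extensions may be inseparable. Let $K$ be a global function field and $x$ a place of $K$. A {\em Frobenius element} at $x$ is an element of a decomposition group which induces the arithmetic Frobenius. An $\ell$-adic representation is {\em integral at $x$} if the eigenvalues of such an element are algebraic integers. The Tate module of an abelian variety is integral at every place (see \cite[IX]{sga7}).

By $\cA_3$ we denote the moduli space over $\Ff_p$ of principally polarized abelian threefolds. For such a threefold $J$ and a prime $\ell\ne p$ let $\omega\in\Lambda^2T_\ell J(-1)$ be the class of the polarization, and put
$$H_\Zz(J):=\Lambda^3T_\ell J(-1)/(\omega\wedge T_\ell J),\qquad H(J):=H_\Zz(J)\otimes\Qq_\ell.$$
By Poincar\'e duality $H_\Zz(J)$ is a quotient of $H^3(\ol J,\Zz_\ell(2))$. It is free of rank $14$ and pure of weight $-1$, and $H(J)$ is irreducible under every open subgroup of $\Sp(T_\ell J)$. For a curve $C/L$ of genus three we let $\nu(C)\in H^1(\Gal(L),H_\Zz(J(C)))$ be the image of the $\ell$-adic Abel--Jacobi class of $z(C)$ (see \cite[\S~9]{jannsen}). We often view a cocycle $u$ as the affine action $(g,h)\mapsto gh+u(g)$.

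\section{Preliminaries}
From here up to the proof of Theorem~\ref{thm-main}, let $K$ be a global function field of characteristic $p$. Let $A/K$ be a principally polarized ordinary abelian threefold whose moduli point is not algebraic over $\Ff_p$. For an odd prime $\ell\ne p$ put $T:=T_\ell A$, $H_\Zz:=H_\Zz(A)$ and $H:=H(A)$, and let $\rho$ be the representation of $\Gal(K)$ on $T$. We replace $K$ by a finite extension whenever this is convenient.

For the following statement we refer to \cite[Thms.~1.2 and 1.3]{bgp}.

\begin{thm}(Deligne, Grothendieck, Serre)\label{thm-mono}
After a finite extension of $K$, the Zariski closures of $\rho(\Gal(K))$ and of $\rho(\Gal(\ol\Ff_pK))$ are connected. The second one is semisimple, and $\rho(\Gal(\ol\Ff_pK))$ is open in its group of $\Qq_\ell$-points.
\end{thm}

We assume that this extension has been made. A subspace of $H$ which is stable under an open subgroup of $\Gal(K)$ is then stable under $\Gal(K)$. For $L/K$ finite put $L_\infty:=\ol\Ff_pL(A[\ell^\infty])$.

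\begin{coro}\label{cor-mono}
Let $V$ be a subquotient of $H$.
\begin{enumerate}
\item[(a)] For $L/K$ finite, the restriction $H^1(\Gal(L),V)\to\Hom(\Gal(L_\infty),V)$ is injective.
\item[(b)] The group $\Gal(\ol\Ff_pK)$ acts trivially on $\det V$.
\item[(c)] A representation which is trivial on $\Gal(\ol\Ff_pK)$ and integral at one place is integral at all places.
\end{enumerate}
\end{coro}
\begin{proof}
The $\ell$-adic Lie group $\Gal(L_\infty/\ol\Ff_pL)$ has a semisimple Lie algebra. So its $H^1$ with values in $V$ vanishes, by the theorems of Whitehead and Lazard. On its invariants in $V$ the Frobenius of the constant field does not have the eigenvalue $1$, because $V$ has weight $-1$. This gives (a). Part (b) holds because a connected semisimple group has no non-trivial characters. In (c) all Frobenius elements act as positive powers of one operator.
\end{proof}

\begin{thm}(Oort and Ueno \cite{ou}, Torelli, Serre \cite{lauter})\label{thm-torelli}
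Let $J$ be a principally polarized abelian threefold over a perfect field $L$ which is geometrically indecomposable as a polarized variety. Over an extension of $L$ of degree at most $2$ it is isomorphic to the Jacobian of a smooth curve. Over $\ol L$, the pair consisting of the curve and the isomorphism is unique up to the sign of the isomorphism.
\end{thm}

A {\em marked curve} is a pair $(C,\psi)$, where $C/\ol K$ is a smooth projective curve of genus three and $\psi\colon J(C)\to A_{\ol K}$ is a prime-to-$p$ quasi-isogeny which preserves the polarizations. Put
$$\nu(C,\psi):=\psi_*\nu(C)\in\varinjlim_{L}H^1(\Gal(L),H).$$
If $n\psi$ is an isogeny, this is $n^{-3}$ times the class of the cycle $(n\psi)_*z(C)$.

Let $r\ne p$ be a prime. A self-dual lattice $T'\subset V_rA$ determines a principally polarized threefold $A'$, together with a polarized $r$-power quasi-isogeny $A'\to A_{\ol K}$ which maps $T_rA'$ onto $T'$. If $A'$ is indecomposable, Theorem~\ref{thm-torelli} gives a marked curve. Its class is defined on a subgroup of index at most $2$ in the stabilizer of $T'$ in $\Gal(K)$.

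\begin{thm}(Chai \cite[Thm.~2]{chai})\label{thm-chai}
The $r$-power Hecke orbit of an ordinary closed point of $\cA_3$ is Zariski dense.
\end{thm}

It is enough here to use self-dual lattices. Indeed, the orbit under all similitudes is the union of this smaller orbit and its image under one finite correspondence.

\section{Isogenies and degeneration}\label{sec-boundary}
Fix a prime $r\notin\{p,\ell\}$ and let $\II$ be the set of the threefolds $A'$ attached to the self-dual lattices in $V_rA$. We let $v$ run through the valuations of $\ol K$ which extend a normalized valuation of $K$. They carry the usual measure: if $L/K$ is finite and $w$ is a place of $L$ above $x$, then the $v$ above $w$ have mass $\deg(x)[L_w:K_x]/[L:K]$.

For $A'\in\II$ let $Y_v(A')$ be the cocharacter lattice of the toric part of the semistable reduction at $v$. It has rank at most $3$, and $Y_v(A')\otimes\Zz_r(1)$ is a direct summand of $T_rA'$. Let $Q_v$ be the positive definite form on $Y_v(A')$ which is dual to the monodromy pairing. These data are functorial for polarized quasi-isogenies (see \cite[IX]{sga7}). Put
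$$\mu_v(A'):=\Big(\sum_{y\in Y_v(A')\ \mathrm{primitive}}Q_v(y)^{-2}\Big)^{1/2},\qquad\beta(A'):=\int\mu_v(A')\,dv.$$
The sum converges because the rank is less than $4$. It is zero at the places of good reduction.

\begin{prop}\label{prop-beta}
Let $W\subsetneq\cA_3$ be closed and let $\eta>0$. Then there exists $A'\in\II$ with $A'\notin W$ and $\beta(A')<\eta$.
\end{prop}
\begin{proof}
We first show that $\inf_\II\beta=0$. Fix $n\ge1$. For a Lagrangian direct summand $P$ of $T_rA$ let $A_P$ be attached to the lattice $r^{-n}P+r^nT_rA$. For $y\in Y_v(A)$ primitive let $i(y)$ be the largest $i\le2n$ with $y\in P+r^iT_rA$. The primitive vectors of $Y_v(A_P)$ are then the $r^{n-i(y)}y$.

Choose $P$ at random, for the $\Sp(T_rA)$-invariant probability measure. Since $\Sp(T_rA)$ is transitive on primitive vectors, the probability that $i(y)\ge i$ is at most $r^{-3i}$. Hence the mean of $\mu_v(A_P)^2$ is at most
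$$\mu_v(A)^2\sum_{i=0}^{2n}r^{-3i}r^{4(i-n)}\le2r^{-2n}\mu_v(A)^2.$$
So the mean of $\beta(A_P)$ is at most $\sqrt2\,r^{-n}\beta(A)$, which tends to zero.

Call two self-dual lattices $d$-close if each contains $r^d$ times the other. Let $W_d$ be the set of points of $\cA_3$ all of whose $d$-close neighbours lie in $W$. It is closed, because Hecke correspondences are finite \'etale on the moduli stack. The decreasing sequence $(W_d)$ becomes stationary, say at $d$, and then $W_d$ is Hecke stable. Since $W_d\subset W$, Theorem~\ref{thm-chai} shows that $W_d$ contains no ordinary point. Thus every $A''\in\II$ has a $d$-close neighbour $A'\notin W$. As $\beta(A')\le r^{2d}\beta(A'')$, we are done.
\end{proof}

\section{The Ceresa torsor}\label{sec-torsor}
We may assume that $A[\ell]\subset A(K)$. Let $\Ff_q\subset K$ be a finite field which contains the $\ell$-th roots of unity. Let $M/\Ff_q$ be the moduli space of stable curves of compact type and genus three with a symplectic isomorphism $T/\ell T\to J[\ell]$. It is a smooth geometrically connected variety of dimension $6$ (see \cite{dm}). Let $X\supset M$ be the normalization in $M$ of the coarse moduli space of stable curves. Then $X\smallsetminus M$ is the support of an effective Cartier divisor $\Delta$, a multiple of the divisor of non-separating nodes.

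Let $\lambda$ be the Hodge line bundle and $\delta$ the total boundary divisor. By Mumford's formula \cite[Thm.~5.10]{mumford}, the determinant of $\mathrm{Sym}^2H^0(\omega_C)\to H^0(\omega_C^{2})$ is a section of $\lambda^9(-\delta)\subset\lambda^9$. A smooth curve is a zero of it if and only if it is hyperelliptic. Passing to a power, we get a line bundle $\LL$ on $X$ and a section $\chi$ of $\LL$. Let $D$ be the zero locus of $\chi$ in $M$.

The bundle $\lambda$ is ample on the minimal compactification of $\cA_3$ (see \cite[V.2]{fc}). Hence $\LL$ is nef and big, and the Hodge bundle of $A$ has positive degree. That degree is invariant under prime-to-$p$ isogenies. So all points $y\in M(\ol K)$ which come from marked curves have the same height $h>0$ with respect to $\LL$. Thus, if $\sigma$ is a section of $\LL^m$ on a finite cover of $X$ and $y'$ is a point above $y$ with $\sigma(y')\ne0$, then
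\begin{equation}\label{eq-height}
\int v(\sigma(y'))\,dv=mh.
\end{equation}
Suppose that $y$ comes from $A'\in\II$. A non-separating edge of length $e$ in the dual graph of the stable reduction at $v$ defines a primitive vector of $Y_v(A')$ on which $Q_v$ is at most $1/e$. There are at most six edges. So the local intersection number with $\Delta$ satisfies
\begin{equation}\label{eq-delta}
v(\Delta(y))\le c_0\,\mu_v(A')
\end{equation}
for a constant $c_0$ which depends only on $\Delta$.

The map $\iota$ extends to the universal curve over $M$: one takes the unique twist of $\OO(4x)\otimes\omega_C^{-1}$ by boundary divisors which has multidegree zero. Hence $z(C)$ is defined over $M$. Its Abel--Jacobi class is given by a torsor $\PP$ on $M$ under the lisse sheaf $H_\Zz(J)$, whose fibre at a curve $C$ has class $\nu(C)$.

A {\em frame} at a geometric point of $M$ consists of a symplectic similitude $T\to T_\ell J$ which lifts the level structure, and of a point of $\PP$. A frame identifies the fibre of $\PP\otimes\Qq_\ell$ with the affine space $H$. The frames form a torsor $Z_\infty\to M$ under the pro-$\ell$ group
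$$\GG:=H_\Zz\rtimes\{g\in\GSp(T):g\equiv1\bmod\ell\}.$$
Frames modulo $\ell^n$ form a finite \'etale cover $Z_n\to M$. Let $\ol Z_n$ be the normalization of $X$ in $Z_n$.

\begin{lemm}\label{lem-torsor}
\begin{enumerate}
\item[(a)] Every irreducible component $D_0$ of $D$ has a normal connected finite cover $\tilde D_0$ on which $\PP\otimes\Qq_\ell$ contains a lisse family of affine subspaces $\fa$ with the following property: the direction of $\fa$ is a quotient of a direct summand of $V_\ell J$ of rank at most $4$.
\item[(b)] The monodromy group of $Z_\infty\to M$ is open in $\GG$.
\end{enumerate}
\end{lemm}
\begin{proof}
By normality it suffices to find $\fa$ over a finite extension of the function field of $D_0$. The generic curve $C$ of $D_0$ is either smooth and hyperelliptic, or it consists of a curve $C_2$ of genus two and an elliptic curve $E$ attached at a point $P$.

In the first case the hyperelliptic involution turns $\iota$ into $-\iota$. So $z(C)=0$, and we can take for $\fa$ a point. In the second case put $B:=J(C_2)$ and $\xi:=2P-K_{C_2}\in B$. Then $J(C)=B\times E$, and
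$$\iota(x)=(4x-2K_{C_2}-\xi,\,0)\ \text{ on }C_2,\qquad\iota(x)=(\xi,\,4x-4P)\ \text{ on }E.$$
So $\iota_*[C]$ is the sum of the translates by $-\xi$ and by $\xi$ of two symmetric cycles, of classes $16\omega_B$ and $16\omega_E$. Let $[\xi]$ be the Kummer class of $\xi$, with values in $T_\ell B$. Since $\omega=\omega_B+\omega_E$, we get
\begin{equation}\label{eq-reducible}
\pm\nu(C)=32\,[\xi]\wedge(\omega_E-\omega_B)=64\,[\xi]\wedge\omega_E.
\end{equation}
So there is a Galois stable affine subspace with direction $V_\ell B\wedge\omega_E$. This proves (a).

The geometric monodromy group of $T_\ell J$ is open in $\Sp(T)$ by \cite[\S~5]{dm}, and the cyclotomic character has open image. Now fix $C_2$ and $E$ over $\ol\Ff_p$ and let $P$ vary. This gives a curve in $M$ with constant Jacobian. By \eqref{eq-reducible} its monodromy group is a non-zero group of translations. Since $H$ is irreducible, the translations in the monodromy group of $M$ form an open subgroup of $H_\Zz$, and (b) follows.
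\end{proof}

A {\em chart} consists of an effective ample Cartier divisor $E$ on $X$ with $U:=X\smallsetminus E\subset M$, an \'etale map $(t_1,\dots,t_6)\colon U\to\Aa^6$, and a trivialization $\sigma_0$ of $\LL$ on $U$. It has a Taylor homomorphism $f\mapsto\sum_j(\partial_jf)\tau^j$, determined by $\partial_0=\mathrm{id}$, $t_1\mapsto t_1+\tau$ and $t_i\mapsto t_i$ for $i>1$. This extends uniquely to every \'etale $U$-scheme and commutes with deck transformations.

\begin{lemm}\label{lem-taylor}
For every chart there is an integer $c$ such that, for all $n,a,j$, the operator $\partial_j$ maps $H^0(\ol Z_n,\OO(aE))$ to $H^0(\ol Z_n,\OO((a+cj)E))$.
\end{lemm}
\begin{proof}
Since $\ol Z_n$ is normal, it suffices to bound the order of poles above the generic point of a component of $E$. The local ring $R$ of $X$ there is a localization of an algebra $\Ff_q[f_1,\dots,f_s]$, where we may assume that $\pi:=f_1$ is a uniformizer. Each $f_i$ is separable over $\Ff_q(t_1,\dots,t_6)$. So its Taylor series has a positive $\pi$-adic radius of convergence, by the implicit function theorem. Put $\tau=\pi^c\tau'$ with $c$ large. The Taylor homomorphism then maps $R$ to $R[[\tau']]$, and it maps $\pi$ to $\pi w$ with $w\in1+\tau'R[[\tau']]$.

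It extends to a homomorphism $R^{\mathrm{sh}}\to R^{\mathrm{sh}}[[\tau']]$ of the strict henselization. Since $\GG$ is pro-$\ell$, a strict henselization of $\ol Z_n$ above $R$ has the form $R'=R^{\mathrm{sh}}[\pi^{1/e}]$ with $e$ a power of $\ell$. The unique extension of the Taylor homomorphism sends $\pi^{1/e}$ to $\pi^{1/e}w^{1/e}$. It therefore sends every $f$ in the fraction field of $R'$ into $fR'[[\tau']]$. This says that $\partial_jf\in\pi^{-cj}fR'$.
\end{proof}

\section{Non-vanishing}
The goal of this section is the following result.

\begin{thm}\label{thm-nonvan}
Let $\pr\colon H\to V$ be a surjection of $\Gal(K)$-modules. Assume that $\dim V\ge5$, or that $V$ is integral at no place of $K$. Then there is a marked curve with $\pr(\nu(C,\psi))\ne0$.
\end{thm}

{\em For the rest of this section we suppose that the conclusion fails.}

Let $(C,\psi)$ be a marked curve attached to some $A'\in\II$, defined over a field $L$ as after Theorem~\ref{thm-torelli}, and let $y\in M(L)$ be the corresponding point. The isomorphism $\psi^{-1}\colon T\to T_\ell J(C)$, together with any point of $\PP$, is a frame $y'$ at $y$. In this frame $\Gal(L)$ acts affinely on $H$ and on $V$, with linear part given by $\rho$. By our supposition it has a fixed point in $V$.

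\begin{lemm}\label{lem-theta}
There is a finite set $\Theta\subset V$, independent of $A'\in\II$, such that for a suitable choice of $y'$ this fixed point lies in $\Theta$.
\end{lemm}
\begin{proof}
A common quotient of a compact $\ell$-adic and a compact $r$-adic Lie group is finite. So $\rho(\Gal(K(A[r^\infty])))$ is open in $\rho(\Gal(K))$. Let $\varphi$ be the image of a Frobenius element at a good place. Then there is an $a\ge1$, independent of $A'$, with $\varphi^a\in\rho(\Gal(L))$. The fixed point lies in the lattice $(1-\varphi^a)^{-1}\pr(H_\Zz)$. By changing the point of $\PP$ we can translate it by any element of $\pr(H_\Zz)$.
\end{proof}

We always choose $y'$ in this way. Call an affine subspace of $H$ {\em special} if its image in $V$ meets $\Theta$ and is different from $V$. For each component $D_0$ of $D$ fix a geometric generic point $\zeta$ of $\tilde D_0$. An irreducible component $D'$ of the preimage of $D_0$ in $Z_n$ is {\em special} if each of its points above $\zeta$ is the reduction of a frame in which $\fa_\zeta$ is special.

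\begin{lemm}\label{lem-section}
There are $n,m\ge1$ and a section $\sigma$ of $\LL^m$ on $\ol Z_n$, non-zero on every component, such that $\sigma/\chi^{2m}$ has no pole along any special component.
\end{lemm}
\begin{proof}
Fix $D_0$, and identify $\fa_\zeta$ with a subspace $\fa_0$ of $H$ by means of some frame. The other frames give the subspaces $g\fa_0$ for $g\in\GG$. Let $d$ be the maximum of $\dim\pr(g\fa_0)$. For $\theta\in\Theta$ consider the dimension of the linear span of $\pr(g\fa_0)-\theta$. Varying the translation part of $g$, we see that its generic value is $\min(d+1,\dim V)$. If $g\fa_0$ is special, it is smaller than this for some $\theta$. So these $g$ lie in a proper Zariski closed subset of $\GG$, which is closed and of Haar measure zero. It follows that
\begin{equation}\label{eq-small}
\sum_{D'\ \mathrm{special}}\deg(D'/D_0)=o(\deg(Z_n/M))\qquad\text{as }n\to\infty.
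\end{equation}
Let $Z$ be a connected component of $\ol Z_n$. Since $\LL$ is nef and big, Lemma~\ref{lem-torsor}(b) gives a constant $c_1>0$, independent of $n$, such that
$$h^0(Z,\LL^m)\ge c_1\deg(Z_n/M)\,m^6\qquad\text{for }m\gg0.$$
Let $b$ be the order of $\chi$ along $D_0$. Choose a chart which meets $D_0$ and in which $t_1$ is an equation of $D_0$. A section $\sigma$ vanishes to order $2mb$ along $D'$ if and only if $\partial_j(\sigma/\sigma_0^m)$ vanishes on $D'$ for $0\le j<2mb$. By Lemma~\ref{lem-taylor} these functions are sections of $\OO(c_2mE)$, with $c_2$ independent of $n$ and $m$. The closure of $D'$ is finite over the five-dimensional closure of $D_0$. So for $m\gg0$ the component $D'$ imposes at most $c_3\deg(D'/D_0)\,m^6$ linear conditions, with $c_3$ independent of $n$. By \eqref{eq-small} we may take first $n$ and then $m$ so large that on each $Z$ there are fewer conditions than sections.
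\end{proof}

\begin{lemm}\label{lem-local}
There is a constant $c_4$ such that for all $A'$, $y$, $y'$ as above and all $v$ one has
$$v(\sigma(y'))\ge2m\,v(\chi(y))-c_4\,\mu_v(A').$$
\end{lemm}
\begin{proof}
After enlarging $\Ff_q$, we can cover $M$ by finitely many charts in each of which some $\partial_j(\chi/\sigma_0)$ is a unit. For this it suffices to choose, at a given point, coordinates whose first axis is not contained in $D$. The divisors $E$ of these charts intersect in the support of $\Delta$. By the Nullstellensatz and \eqref{eq-delta}, one of the charts satisfies
$$e:=v(E(y))=O(\mu_v(A')).$$
Here and below the implied constants do not depend on $A'$ or $v$. We work in this chart.

For a regular function $f$ on the part of some $Z_{n'}$ above $U$, put $f(\tau):=\sum_j(\partial_jf)(y')\tau^j$ and
$$w(f):=\inf_j\big(v((\partial_jf)(y'))+cej\big).$$
If $f$ is a section of $\OO(aE)$, then $w(f)\ge-ae$ by Lemma~\ref{lem-taylor}. So for every $n'$ all these series are bounded analytic functions on the same disc $v(\tau)>ce$, and $w$ is their Gauss valuation. For $f_1:=\sigma/\sigma_0^m$ and $f_2:=\chi/\sigma_0$ we have $w(f_1)\ge-O(e)$ and, by the choice of the charts, $w(f_2)\le O(e)$.

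We claim that $f_1(\tau)/f_2(\tau)^{2m}$ has no pole in the disc. If so, then by Weierstrass preparation it is bounded, with Gauss valuation $w(f_1)-2m\,w(f_2)\ge-O(e)$. Evaluation at $\tau=0$ then proves the lemma.

Let $\tau_0$ be a zero of $f_2(\tau)$. It lies in a finite extension $F$ of the completion of $L$ at $v$. Evaluation at $\tau_0$ defines a point $y_0\in D(F)$ and a frame $y_0'$ at $y_0$. An element of $\Gal(F)$ moves $y'$ by a deck transformation. The $\partial_j$ commute with deck transformations, so it moves $y_0'$ by the same one. Hence the actions of $\Gal(F)$ on $T$ and on the affine space $H$ are the same in the frames $y'$ and $y_0'$. In particular $\Gal(F)$ fixes a point $\theta\in\Theta$.

Let $D_0$ be a component of $D$ through $y_0$, and let $\tilde y_0$ be any point of $\tilde D_0$ above $y_0$. We enlarge $F$ so that $\tilde y_0$ is rational. In the frame $y_0'$, the fibre of $\fa$ at $\tilde y_0$ is a $\Gal(F)$-stable affine subspace $\fa_1$ of $H$. We show that it is special.

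The direction of $\pr(\fa_1)$ is the image of a $\Gal(F)$-equivariant map $N\to V$, where $N$ is a direct summand of $V_\ell A$ of dimension at most $4$. Since $N$ is integral, our hypothesis on $V$ shows that the cokernel $V'$ is non-zero. By \cite[1.8.4]{weil2}, both $N$ and $V$ satisfy the weight-monodromy property in weight $-1$. This property says that the powers of the monodromy operator induce certain isomorphisms between weight spaces, so it passes to $V'$. Therefore the inertia invariants of $V'$ have weights at most $-1$, and $V'$ has no non-zero $\Gal(F)$-invariants. The image of $\pr(\fa_1)-\theta$ in $V'$ is invariant. Hence $\theta\in\pr(\fa_1)$, and $\fa_1$ is special.

Now let $D'\subset Z_n$ be a component above $D_0$ through the reduction of $y_0'$, and let $z$ be a point of $D'$ above $\zeta$. The connected component of $\tilde D_0\times_MZ_n$ through $(\zeta,z)$ maps onto $D'$. So it contains a point of the form $(\tilde y_0,\,y_0'\bmod\ell^n)$. Transport along an \'etale path in this component turns $y_0'$ into a frame at $\zeta$ which reduces to $z$, and in which $\fa_\zeta$ equals $\fa_1$. Thus $D'$ is special.

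By Lemma~\ref{lem-section}, and since $Z_n$ is smooth, $f_1/f_2^{2m}$ is regular at the reduction of $y_0'$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-nonvan}]
Let $W\subset\cA_3$ be the closure of the images of $D$ and of the zero locus of $\sigma$ in $Z_n$. It has dimension at most $5$ and contains all decomposable threefolds. Every $A'\in\II$ outside $W$ gives points $y,y'$ with $\chi(y)\ne0$ and $\sigma(y')\ne0$. Integrating the inequality of Lemma~\ref{lem-local} and using \eqref{eq-height}, we find
$$mh\ge2mh-c_4\,\beta(A').$$
Since $h>0$, this contradicts Proposition~\ref{prop-beta}.
\end{proof}

\section{Infinite rank}
So far $\ell$ was arbitrary, and we now choose it. Enlarge $K$ so that $A[n]\subset A(K)$ for some $n\ge3$ prime to $p$. Then the Frobenius eigenvalues at a good place generate a torsion-free group. By Chebotarev's theorem, the largest number of distinct eigenvalues is attained at infinitely many good places. Pick one with ordinary reduction. Let $F$ be a Frobenius element there, and let $q_0$ be the order of the residue field.

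Take an odd $\ell\ne p$ for which the eigenvalues of $\varphi:=\rho(F)$ lie in $\Qq_\ell$. The element $\varphi$ is semisimple. Again by Chebotarev's theorem, no element of $\rho(\Gal(K))$ has more distinct eigenvalues than $\varphi$. These properties persist when we enlarge $K$ and replace $F$ by a power.

An {\em adapted basis} of $V_\ell A$ is a symplectic basis $e_1^\pm,e_2^\pm,e_3^\pm$ of eigenvectors of $\varphi$. Let $\pi_i^\pm$ be the eigenvalues, so that $\pi_i^+\pi_i^-=q_0$. The diagonal torus has $14$ distinct weights on $H$. For $\epsilon\in\{\pm\}^3$ let $H_\epsilon$ be the weight line spanned by $e_1^{\epsilon_1}\wedge e_2^{\epsilon_2}\wedge e_3^{\epsilon_3}$, and let $p_\epsilon$ be the projector onto it. On $H_\epsilon$ the eigenvalue of $\varphi$ is $\pi_1^{\epsilon_1}\pi_2^{\epsilon_2}\pi_3^{\epsilon_3}/q_0$.

We consider three $\Gal(K)$-stable subspaces of $H$:
\begin{itemize}
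\item $H^\geo$ is the space of invariants of $\Gal(\ol\Ff_pK)$;
\item $H^\Int$ is the largest stable subspace on which the eigenvalues of $\varphi$ are algebraic integers;
\item $H^\Cer$ is the span of the images of all the homomorphisms $\Gal(L_\infty)\to H$ obtained by restricting the classes $\nu(C,\psi)$.
\end{itemize}
In this section $\pr$ denotes the projection $H\to H/H^\Int$. Let $\cS$ be the $\Qq_\ell$-span of the classes $\pr(\nu(C,\psi))$.

\begin{lemm}\label{lem-cer}
\begin{enumerate}
\item[(a)] The quotient $H/H^\Cer$ has dimension at most $4$ and is integral at some place.
\item[(b)] The quotient $H/H^\Int$ has no non-zero $\Gal(\ol\Ff_pK)$-invariants. In particular it contains no $\Gal(K)$-stable line.
\end{enumerate}
\end{lemm}
\begin{proof}
By Corollary~\ref{cor-mono}(a) all classes $\nu(C,\psi)$ vanish in $H/H^\Cer$. So (a) follows from Theorem~\ref{thm-nonvan}.

The group $\Gal(\ol\Ff_pK)$ acts semisimply, so there is a $\Gal(K)$-equivariant projection $H\to H^\geo$, and it maps $H^\Cer$ onto $H^\Cer\cap H^\geo$. The projection of a class $\nu(C,\psi)$ restricts to a Frobenius equivariant homomorphism from the geometric fundamental group of a curve over a finite field to $H^\geo$. Its image is a quotient of the first homology of that curve, hence integral. Thus $H^\Cer\cap H^\geo$ is integral at all places. The quotient of $H^\geo$ by this subspace embeds into $H/H^\Cer$. By (a) and Corollary~\ref{cor-mono}(c) it is integral at all places too. So $H^\geo\subset H^\Int$, and (b) follows from semisimplicity and Corollary~\ref{cor-mono}(b).
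\end{proof}

\begin{lemm}\label{lem-key}
Assume that $\cS$ is finite-dimensional. Let an adapted basis and $\epsilon$ be given with $H_\epsilon\not\subset H^\Int$. Then $p_\epsilon(H^\Cer)=0$.
\end{lemm}
\begin{proof}
Let $(C,\psi)$ be a marked curve. We may replace $A$ by $J(C)$ and enlarge $K$. So we assume that $A=J(C)$ over $K$, and that $\cS$ is represented by a finite-dimensional space of cocycles on $\Gal(K)$. For $s\in\cS$ let $\|s\|$ be the maximum of the norm of $s$ on $\Gal(K_\infty)$. By Corollary~\ref{cor-mono}(a) this is a norm on $\cS$.

Let $u\colon\Gal(K)\to H_\Zz$ represent $\nu(C)$ and let $\kappa\in\Gal(K_\infty)$. We have to show that $p_\epsilon u(\kappa)=0$. If $g$ does not have the eigenvalue $1$ on $H$, let $o(g)$ be its fixed point for the affine action given by $u$. For $a\ge1$ we have
$$o(\kappa F^a)=o(F)+(1-\varphi^a)^{-1}u(\kappa).$$
The powers $\varphi^a$ come arbitrarily close to $1$. So it suffices to bound $p_\epsilon o(\kappa F^a)$ independently of $a$. Put $\Lambda:=(1-\varphi^2)^{-1}H_\Zz\supset H_\Zz$, and fix $a$.

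{\em Step 1: choice of a place.} By Chebotarev's theorem there is a place $x$ of good reduction of $C$, with a Frobenius element $F_x$ whose image in $H_\Zz\rtimes\GSp(T)$ is as close as we like to that of $\kappa F^a$. Then $o(F_x)$ is close to $o(\kappa F^a)$. By the maximality property of $\varphi$, the semisimple element $\varphi_x:=\rho(F_x)$ has as many distinct eigenvalues as $\varphi$. So these lie in $\Qq_\ell$, and the eigenprojectors of $\varphi_x$ are close to those of $\varphi$.

No eigenvalue of $\mathrm{Ad}(\varphi)$ is a root of unity other than $1$. So the $a$-th power map of the Lie group $\rho(\Gal(K))$ is a local homeomorphism at $\varphi$. Hence $\varphi_x=\varphi'^a$ for some $\varphi'=\rho(F')$ close to $\varphi$, and we may assume that $(1-\varphi'^2)^{-1}H_\Zz=\Lambda$. By maximality again, $\varphi'$ and $\varphi_x$ have the same eigenspaces.

{\em Step 2: choice of an endomorphism.} By Tate's theorem \cite{tate}, the commutant of $\varphi_x$ is $\End(A_x)\otimes\Qq_\ell$. Take a regular diagonal element of $\mathfrak{sp}(V_\ell A)$. Replace it by its block diagonal part with respect to the eigenspaces of $\varphi_x$, and approximate the result by an element of $\End(A_x)\otimes\Qq$ which is skew for the Rosati involution. This element generates a product $\mathscr{E}$ of CM fields, of total degree $6$, in which $\ell$ splits completely. Moreover $\mathscr{E}$ is diagonal in a symplectic basis close to the given one. Let $H'_\epsilon$ and $p'_\epsilon$ be the corresponding line and projector. They are as close as we like to $H_\epsilon$ and $p_\epsilon$. In particular $\pr(H'_\epsilon)\ne0$.

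The three basis vectors selected by $\epsilon$ correspond to three primes of $\mathscr{E}$ above $\ell$, one from each conjugate pair. Let $\gamma$ generate a power of their product. A suitable power $\alpha$ of $\bar\gamma/\gamma$ is a unit of $\End(A_x)[1/\ell]$ which preserves the polarization. Its eigenvalue $\varpi$ on $H'_\epsilon$ is $\ell$-adically larger than all its other eigenvalues on $H$. So
\begin{equation}\label{eq-limit}
\varpi^{-i}\alpha^i\longrightarrow p'_\epsilon\qquad\text{as }i\to\infty.
\end{equation}

{\em Step 3: comparison of fixed points.} The threefold attached to the self-dual lattice $\alpha^iT$ has reduction isomorphic to $A_x=J(C_x)$, by means of $\alpha^i$. It is therefore indecomposable, and it gives a marked curve $(C_i,\psi_i)$. By Theorem~\ref{thm-torelli} the reduction of this pair is $(C_x,\pm\alpha^i)$. The class $\nu(C_i,\psi_i)$ is represented by a cocycle $u_i$ with values in $\alpha^iH_\Zz$, defined on a subgroup of index at most $2$ in the stabilizer of $\alpha^iT$. This subgroup contains $F_x^2$ and $F'^2$, because $\alpha$ commutes with $\varphi_x$ and $\varphi'$. Write $o_i$ for fixed points with respect to $u_i$. Then
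\begin{equation}\label{eq-fixed}
o_i(F_x^2)\in\pm\alpha^io(F_x)+\alpha^iH_\Zz,\qquad o_i(F'^2)\in\alpha^i\Lambda.
\end{equation}
The first relation holds because Abel--Jacobi classes are compatible with specialization. The second holds because $o_i(F'^2)=(1-\varphi'^2)^{-1}u_i(F'^2)$.

Let $s_i\in\cS$ be cohomologous to $\pr\circ u_i$. The set $s_i(\Gal(K_\infty))$ is $\Gal(K)$-stable, and twice this set lies in $\pr(\alpha^iH_\Zz)$. By \eqref{eq-limit}, the distance of the points of $\varpi^{-i}s_i(\Gal(K_\infty))$ from the line $\pr(H'_\epsilon)$ tends to zero uniformly. The same then holds for any fixed Galois translate of that line. By Lemma~\ref{lem-cer}(b) some translate is a different line. Hence $\|\varpi^{-i}s_i\|\to0$.

A coboundary moves all fixed points by the same translation. So $\pr(o_i(F_x^2)-o_i(F'^2))$ is the value at $s_i$ of a linear map on $\cS$ which does not depend on $i$. After multiplication by $\varpi^{-i}$ it therefore tends to zero. Now \eqref{eq-limit} and \eqref{eq-fixed} give $\pr(p'_\epsilon o(F_x))\in\pr(p'_\epsilon\Lambda)$. As $\pr$ is injective on $H'_\epsilon$, this means that $p'_\epsilon o(F_x)\in p'_\epsilon\Lambda$. The approximations in Steps 1 and 2 were arbitrarily good, so $p_\epsilon o(\kappa F^a)\in p_\epsilon\Lambda$. This bound is independent of $a$.
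\end{proof}

\begin{thm}\label{thm-infinite}
The space $\cS$ is infinite-dimensional.
\end{thm}
\begin{proof}
Suppose not. By Lemmas~\ref{lem-cer}(a) and \ref{lem-key}, in every adapted basis there are at most four $\epsilon$ with $H_\epsilon\not\subset H^\Int$.

Since the reduction is ordinary, at each place of $\ol\Qq$ above $p$ exactly one of $\pi_i^+,\pi_i^-$ is a unit. So each such place selects an $\epsilon$. Let $\Sigma$ be the set of the selected $\epsilon$. By complex conjugation $\Sigma=-\Sigma$. For $\epsilon\in\Sigma$ the eigenvalue of $\varphi$ on $H_\epsilon$ is not integral. Hence $\Sigma$ has two or four elements, and after relabelling the basis
$$\Sigma=\{\pm(+,+,+)\}\qquad\text{or}\qquad\Sigma=\{\pm(+,+,+),\ \pm(+,+,-)\}.$$
Below we write $f_i^\pm$ for the dual basis and, ignoring twists, view the dual of $H$ inside $\Lambda^3(V_\ell A)^\vee$.

Assume that $|\Sigma|=4$. Then the annihilator of $H^\Cer$ is the sum of the two planes
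$$f_1^+\wedge f_2^+\wedge\langle f_3^+,f_3^-\rangle\qquad\text{and}\qquad f_1^-\wedge f_2^-\wedge\langle f_3^+,f_3^-\rangle.$$
Its decomposable vectors are exactly those which lie in one of the planes. The Zariski closure of $\rho(\Gal(K))$ is connected, so each plane is stable. The first one defines a two-dimensional quotient of $H/H^\Cer$, on whose determinant $\varphi$ acts by $(\pi_1^+\pi_2^+)^2/q_0$. This is not an algebraic integer. By Corollary~\ref{cor-mono}(b) and (c) the determinant is then integral at no place, which contradicts Lemma~\ref{lem-cer}(a).

Assume that $|\Sigma|=2$. Then the quotients $\pi_i^+/\pi_j^+$ are units all of whose conjugates have absolute value one. So they are roots of unity, and hence equal to $1$. Write $\pi^\pm:=\pi_i^\pm$. The centralizer of $\varphi$ in $\Sp(V_\ell A)$ is $\mathrm{GL}_3(\Qq_\ell)$. The space $H$ is the sum of the two lines $H_\epsilon$ with $\epsilon\in\Sigma$ and of the eigenspaces $H^\pm$ for the eigenvalues $\pi^\pm$. Each of $H^+$ and $H^-$ is an irreducible six-dimensional representation of $\mathrm{GL}_3$ and contains three of the lines $H_\epsilon$.

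If one of $H^+,H^-$ is not contained in $H^\Int$, then in a general adapted basis none of its three lines lies in $H^\Int$. Together with $\Sigma$ this gives five such $\epsilon$, which is impossible. So $H^\Int=H^+\oplus H^-$. Its annihilator is spanned by $f_1^+\wedge f_2^+\wedge f_3^+$ and $f_1^-\wedge f_2^-\wedge f_3^-$, and contains no other decomposable lines. By connectedness both lines are stable. So $H/H^\Int$ is a sum of two characters, which contradicts Lemma~\ref{lem-cer}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
First let $A/K$ be as above. An algebraically trivial cycle on $A_{\ol K}$ is the image of a divisor of degree zero on a curve under a correspondence. So its Abel--Jacobi class takes values in the image of the Tate module of a Jacobian, and this image lies in $H^\Int$. We obtain a linear map
$$\Griff^2(A_{\ol K})\otimes\Qq\longrightarrow\varinjlim_LH^1(\Gal(L),H/H^\Int).$$
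By Theorem~\ref{thm-infinite}, the cycles coming from marked curves span an infinite-dimensional subspace of the left hand side.

Now let $A/k$ be as in the theorem. The group $\Griff^2\otimes\Qq$ does not change under isogenies or under extensions of algebraically closed fields. So we may assume that $A$ is principally polarized, and that it is the geometric generic fibre of the universal family over a subvariety $S$ of a fine moduli space over $\Ff_p$. By hypothesis $\dim S>0$. Choose a curve which meets the smooth ordinary locus of $S$. Let $s$ be its generic point and $K$ its function field. Then $A_s/K$ satisfies our standing assumptions.

Specialization of cycles from $A$ to $A_{s,\ol K}$ preserves algebraic equivalence (see \cite[\S~20.3]{fulton}). Every marked curve of $A_s$ lifts to $A$. Indeed, prime-to-$p$ quasi-isogenies lift, a lift of an indecomposable threefold is indecomposable, and Theorem~\ref{thm-torelli} applies. The lifted cycles specialize to the given ones, and (a) follows.

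For (b) we may assume that $Y=A\times Y'$. Let $\vartheta$ be an ample divisor on $Y'$, and send a cycle $z$ on $A$ to $z\times\vartheta^{i-2}$. Intersecting with $A\times\vartheta^{g-1-i}$ and projecting to $A$ returns a non-zero multiple of $z$. So $\Griff^2(A)\otimes\Qq$ injects into $\Griff^i(Y)\otimes\Qq$.
\end{proof}

\end{document}
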